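\documentclass[a4paper]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Hamiltonian cycles and fully packed loops on the honeycomb lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a long honeycomb torus with $V$ vertices, whose circumference is large and congruent to $1$ modulo $3$, has $(3^{3/4}/2)^{V+o(V)}$ Hamiltonian cycles. No region of the lattice with a negligible boundary has a larger growth rate. This confirms the value predicted by Suzuki in 1988. More generally, we establish the formula of Batchelor, Suzuki and Yung for the free energy of the fully packed loop model, for all loop weights $0\le n\le 2$. The main step is to show that the largest eigenvalue of the transfer matrix comes from a real solution of the nested Bethe equations, including in the regime where the associated vertex model has complex weights.
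\end{abstract}

\maketitle

\section{Introduction}

A Hamiltonian cycle visits every vertex of a graph once, and on a lattice it is the standard model of a compact polymer. The basic quantity attached to such cycles is the growth rate of their number per vertex. Kasteleyn computed it for the oriented Manhattan lattice, by a reduction to spanning trees \cite{kas1}. For the honeycomb lattice, Suzuki \cite{suz} predicted the value
\begin{align}
\frac{3^{3/4}}{2}=1.13975\ldots
\label{suzuki}
\end{align}

This prediction belongs to the theory of the fully packed loop model, in which the vertices are covered by disjoint loops of weight $n$. Baxter applied a nested Bethe Ansatz to the case $n=2$ \cite{bax}, and Reshetikhin related the general case to the trigonometric $sl_3$ $R$-matrix \cite{res1}. Following numerical work of Bl\"ote and Nienhuis \cite{bn}, Batchelor, Suzuki and Yung \cite{bsy} obtained the free energy per pair of vertices as
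\begin{align}
f(n)=\int_{-\infty}^{\infty}
\frac{\sinh^2\omega\,\sinh((p-1)\omega)}{\omega\,\sinh(3\omega)\,\sinh(p\omega)}\,d\omega,
\qquad n=2\cos\frac{\pi}{p},\quad 2\le p<\infty,
\label{f}
\end{align}
with $f(2)$ defined by continuity. The number (\ref{suzuki}) is $e^{f(0)/2}$. The derivation assumes that the largest eigenvalue is given by a particular set of real Bethe roots, and that these roots condense with a smooth density.

For the six-vertex model, the corresponding assumptions were studied by Yang and Yang \cite{yy} and have been justified in \cite{koz,dkkmt}. Less is known for fully packed loops. The case $n=1$ is the dimer model \cite{kas2}, and the ordered phase at large $n$ is described in \cite{dpss}, but we know of no proof of (\ref{suzuki}), or of (\ref{f}) on the whole interval. There are two sets of Bethe roots, and the vertex weights are complex for $n<2$. Moreover, to count single cycles one has to put $n=0$ before taking the thermodynamic limit.

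In this paper we prove (\ref{suzuki}) and (\ref{f}). The precise statement is Theorem {\bf\ref{main}}, and the argument has five steps. {\bf 1.} We show that any two states of the loop transfer matrix can be connected without closing a loop, so that its largest eigenvalue at $n=0$ does count Hamiltonian cycles. {\bf 2.} For large $n$ we match this eigenvalue with a solution of the Bethe equations. The formula for the norm of a Bethe vector guarantees that the solution is not spurious. {\bf 3.} We use a sum rule to show that no group of roots can tend to infinity, and continue the match to all $n>0$ by a parity argument. This needs neither uniqueness of the solution nor invertibility of the Gaudin matrix along the way. {\bf 4.} We prove condensation one level at a time, treating the roots of the other level as a positive source. {\bf 5.} We bound all other boundary conditions by reflecting a triangle in its sides.

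The idea of starting from the strongly anisotropic limit comes from the six-vertex literature \cite{yy,dkkmt}. A topological argument was applied to the nested equations of the Hubbard model by Goldbaum \cite{gol}, and our continuation step is a finite-dimensional version of Dancer's analytic bifurcation theory, as presented in \cite{bt}.

Section {\bf 2} defines the model and carries out step {\bf 1}. Section {\bf 3} recalls the nested Bethe Ansatz. Section {\bf 4} identifies the largest eigenvalue, and Section {\bf 5} finds its asymptotics. The main theorem is proved in Section {\bf 6} and discussed in Section {\bf 7}. Appendix {\bf A} evaluates $f(0)$.

\section{Transfer matrix for fully packed loops}

\subsection{Lattice and partition function}

A {\it layer} is a zigzag cycle $a_1b_1a_2b_2\ldots a_Lb_L$, drawn from left to right around a vertical cylinder. A vertical edge with label $j$ descends from $a_j$, and another with label $j$ rises from $b_j$. We stack layers by identifying vertical edges with equal labels, and call the $L$ edges between two layers a {\it row}. Joining $N$ layers cyclically gives the $L\times N$ honeycomb torus, which has $2LN$ vertices.

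A {\it configuration} is a set of occupied edges such that exactly two meet at each vertex. Define
\begin{align}
Z_{L,N}(n)=\sum_{\text{configurations}} n^{\#\text{loops}-1},
\end{align}
so that $Z_{L,N}(0)$ is the number of Hamiltonian cycles of the torus.

We call the empty edges of a row {\it holes}, and the occupied ones {\it strands}. The empty edges form a perfect matching, so all rows have the same number of holes. Until the end of Section {\bf 5} we take
\begin{align}
L=3M+1,\qquad M\ge1,
\end{align}
and consider rows with $M$ holes and $2M+1$ strands.

\subsection{Link states}

A {\it link state} consists of a set $H\subset\mathbb{Z}/L\mathbb{Z}$ of $M$ holes, a distinguished strand called the {\it leg}, and a non-crossing pairing of the other strands. We draw the pairs as arcs in the half-cylinder below the row, and the leg as a curve coming from infinity. Read to the right from the leg, the pairing is a balanced word of $2M$ brackets. There are at most $4^L$ link states.

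A configuration of one layer, placed on a link state $\alpha$, produces a link state $\beta$ and closes some loops. Let $T(n)_{\beta\alpha}$ be the sum of $n^{\#\text{closed loops}}$ over all such layers, and let $\Lambda_L(n)$ be the spectral radius of $T(n)$.

\subsection{Three types of layer}

The following layers can be placed on a row with holes $H$.
\begin{enumerate}
\item[{\bf 1.}] The layer $P$ has upper holes $H$, and its empty zigzag edges are $a_ib_i$ for $i\notin H$. Every strand moves to the previous occupied position.
\item[{\bf 2.}] The layer $P'$ has upper holes $H-1$, and its empty zigzag edges are $b_{i-1}a_i$ for $i\notin H$. Applying $P$ and then $P'$ translates the link state by $-1$.
\item[{\bf 3.}] Let $j\in H$ and $j+1\notin H$. The layer $E_j$ is obtained from $P$ by moving the upper hole $j$ to $j+1$, and making $b_ja_{j+1}$ empty instead of $a_{j+1}b_{j+1}$. It joins the first two strands to the right of $j$ and creates a new arc in their place. All other strands pass through in order.
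\end{enumerate}
The layers $P$ and $P'$ close no loops. The layer $E_j$ closes one only if the two strands which it joins are paired with each other.

\subsection{Connecting two link states}

\begin{lemma}\label{connect}
There is an integer $d=O(L^3)$ with the following property. For any link states $\alpha,\beta$, some stack of exactly $d$ layers takes $\alpha$ to $\beta$, closes no loop, and contains just one path from its bottom to its top.
\end{lemma}

\begin{proof}
By inserting at most $2M$ layers $P$ before $E_j$, we can make $E_j$ join any chosen pair of cyclically adjacent strands. Call this a {\it move}. A move advances one hole by one step, and the choice of the hole is independent of the choice of strands.

We use two operations on the bracket word, neither of which closes a loop. The first joins the leg to the next strand, and sends $(A)B$ to $B()A$, where $A,B$ are balanced. It fixes $w_0=()()\cdots()$, and it increases the number of factors $()$ whenever $A$ is non-empty. Hence it brings any word to $w_0$ within $M^2$ moves. The second replaces a factor $)($ by $()$, and produces any word from $w_0$ within $M^2$ moves. So for every $k\ge 2M^2+M$ we can pass from the word of $\alpha$ to that of $\beta$ in exactly $k$ moves, including $M$ consecutive applications of the first operation to $w_0$. If the strands are numbered starting from the leg, these $M$ moves join the pairs $(1,2),\dots,(2M-1,2M)$. Only one path passes through them.

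The holes of $\alpha$ can be brought to those of $\beta$ in $O(L^2)$ steps. By sending all holes once around the cylinder as well, we make the number of steps at least $2M^2+M$. Further layers $P$ put the leg in the right position. In total we have used $O(L^3)$ layers. Finally, the stacks $P^{2M+1}$ and $(P'P)^L$ fix every link state. Their lengths $2M+1$ and $2L$ are coprime, so they can be used to pad all our stacks to a common length $d=O(L^3)$.
\end{proof}

It follows that $T(n)$ is primitive for all $n\ge0$. By the Perron--Frobenius theorem, $\Lambda_L(n)$ is a simple positive eigenvalue with a positive eigenvector. In particular it is real-analytic for $n\ge0$.

\subsection{Lower bound for $Z_{L,N}(n)$}

Take a stack of $N-d$ layers which sends $\beta$ to $\alpha$ and closes $k$ loops. Put the stack of Lemma {\bf\ref{connect}} on top of it, and repeat periodically. The second stack has a single through path, so the link state above each copy of it is $\beta$, and there is exactly one infinite path. The resulting configuration of the torus therefore has $k+1$ loops. This gives, for $n\ge0$ and $N>d$,
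\begin{align}
Z_{L,N}(n)\ \ge\ \max_{\alpha,\beta}\big(T(n)^{N-d}\big)_{\alpha\beta}\ \ge\ 4^{-L}\Lambda_L(n)^{N-d}.
\label{lower}
\end{align}

\section{Nested Bethe Ansatz}

\subsection{Trigonometric $sl_3$ vertex model}

Colour the edges of a square lattice by $1,2,3$. A vertex whose west, south, east and north edges have colours $i,j,k,l$ receives the weight
\begin{align}
\begin{cases}
\sinh(u+\kappa), & i=j=k=l,\\
\sinh u, & i=k\ne j=l,\\
e^{u\sgn(j-i)}\sinh\kappa, & i=l\ne j=k,
\end{cases}
\label{R}
\end{align}
and all other weights vanish. Let $t(u)$ be the periodic row transfer matrix on $L$ sites, restricted to rows in which the colours $1,2,3$ occur $M+1,M,M$ times. Put $\varphi(z)=\sinh(z+\kappa)/\sinh z$. The Bethe equations for $v_1,\dots,v_{2M}$ and $w_1,\dots,w_M$ are
\begin{align}
\varphi(v_j)^L=\prod_{l\ne j}\frac{\varphi(v_j-v_l)}{\varphi(v_l-v_j)}\prod_k\varphi(w_k-v_j),
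\qquad
\prod_j\varphi(w_k-v_j)=\prod_{l\ne k}\frac{\varphi(w_k-w_l)}{\varphi(w_l-w_k)}.
\label{bethe}
\end{align}
The following is the only result on integrability that we quote.

\begin{theorem}[\cite{bdv,kr,tv,hlprs}]\label{nba}
Suppose that $e^{\kappa}$ is not a root of unity. Consider a solution of (\ref{bethe}) for which no argument of $\varphi$ in (\ref{bethe}) equals $0$ or $\pm\kappa$ modulo $i\pi$, and at which the Jacobian of the logarithms of these equations is non-zero. Then $t(u)$ has the eigenvalue
\begin{align}
\tau(u)=\sinh^L(u+\kappa)\prod_j\varphi(v_j-u)
+\sinh^L u\Big[\prod_j\varphi(u-v_j)\prod_k\varphi(w_k-u)+\prod_k\varphi(u-w_k)\Big],
\label{tau}
\end{align}
whose apparent poles are removable.
\end{theorem}

The nested Bethe Ansatz \cite{bdv,kr} supplies a vector satisfying the eigenvalue equation. Its scalar product with the dual Bethe vector is a non-zero multiple of the Jacobian, so the vector does not vanish. This norm formula is due to Reshetikhin \cite{res2} for the rational $SU(3)$ model, and is proved for the trigonometric model in \cite{tv,hlprs}. We use Theorem {\bf\ref{nba}} only for large $n$.

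\subsection{Specialization to the loop model}

Here we follow \cite{res1}. Let $\eta>0$ and set
\begin{align}
q=e^{\eta},\qquad n=q+q^{-1},\qquad \kappa=i\pi-\eta,\qquad t=t(\eta)/\sinh^L\eta .
\end{align}
At $u=\eta$ the first weight in (\ref{R}) vanishes. The other two, divided by $\sinh\eta$, both equal $q^{\sgn(j-i)/2}\,q^{\sgn(k-l)/2}$. Split each square vertex into a vertex $a$, carrying the west and south edges, and a vertex $b$, carrying the east and north edges. Give the new edge $ab$ the third colour. Then $t$ is a sum over proper edge colourings of a layer, with the first factor assigned to $a$ and the second to $b$.

Regard colour $2$ as empty, orient colour $1$ from a $b$-vertex to an $a$-vertex, and orient colour $3$ the other way. Colourings become oriented configurations. Put $g=1/3$ on the edges $b_ja_{j+1}$, $g=0$ on the edges $a_jb_j$, and $g=-1/3$ on vertical edges. Inspection of the six cases at each type of vertex shows that its weight is
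\begin{align}
q^{\pm1/6+g(\text{incoming edge})-g(\text{outgoing edge})},
\end{align}
with the plus sign for a left turn. The terms $g$ cancel along a loop, and along a path between vertical edges. Such a curve has weight $q^{\vartheta/2\pi}$, where $\vartheta$ is its total turning angle.

\begin{lemma}\label{intertwine}
For $n>2$, the number $\Lambda_L(n)$ is an eigenvalue of $t$.
\end{lemma}

\begin{proof}
Map a link state to the sum over all orientations of its arcs, with the leg oriented upwards. An arc receives the weight $q^{1/2}$ if it runs from its opening to its closing bracket, and $q^{-1/2}$ otherwise. Call this linear map $Y$. After a layer is added, every arc still turns through $\pm\pi$ according to the same rule, and the leg turns through $0$. Closed loops avoid the leg, so they are contractible and contribute $q+q^{-1}$. Hence $tY=YT(n)$. The entries of $Y$ are non-negative and not all zero, so $Y$ does not annihilate the positive eigenvector of $T(n)$.
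\end{proof}

\subsection{Logarithmic form of the Bethe equations}

Define odd functions $\theta_m$ by
\begin{align}
\theta_m'(x)=\frac{\eta\sinh m\eta}{\cosh m\eta-\cos\eta x},
\qquad\text{so that}\qquad
e^{i\theta_m(x)}=\frac{\sinh(\eta(m+ix)/2)}{\sinh(\eta(m-ix)/2)} .
\label{theta}
\end{align}
Substitute $v_j=\eta(1+ix_j)/2$ and $w_k=\eta(2+iy_k)/2$, and introduce the counting functions
\begin{align}
F_1(x)=L\theta_1(x)+\sum_k\theta_1(x-y_k)-\sum_l\theta_2(x-x_l),
\qquad
F_2(y)=\sum_j\theta_1(y-x_j)-\sum_l\theta_2(y-y_l).
\end{align}
The equations (\ref{bethe}) become $e^{iF_1(x_j)}=-1$ and $e^{iF_2(y_k)}=(-1)^{M-1}$. They hold in particular if
\begin{align}
F_1(x_j)=\pi(2j-2M-1),\quad 1\le j\le 2M,
\qquad
F_2(y_k)=\pi(2k-M-1),\quad 1\le k\le M.
\label{log}
\end{align}

We now use $\eps=\eta^2$ as the parameter and let it range over $(-\pi^2/4,\infty)$, so that $n=2\cosh\eta$ ranges over $(0,\infty)$. Dividing the numerator and denominator of $\theta_m'$ by $\eta^2$ shows that $\theta_1,\theta_2$ are real-analytic in $(x,\eps)$ and increasing in $x$. Furthermore,
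\begin{align}
\begin{array}{ll}
\theta_m(x+2\pi/\eta)=\theta_m(x)+2\pi, & \text{if } \eps>0,\\[2pt]
\theta_m(x)=2\arctan(x/m), & \text{if } \eps=0,\\[2pt]
\theta_m(+\infty)=\pi-m\gamma, & \text{if } \eps=-\gamma^2,\ \gamma>0.
\end{array}
\label{regimes}
\end{align}
Call real numbers $\{x\},\{y\}$ {\it regular} if both sequences are strictly increasing and symmetric about $0$, and if $\eps x_{2M}^2<\pi^2$ and $\eps y_M^2<\pi^2$.

\subsection{Product formula for the eigenvalue}

Let $\eta>0$, take a regular solution of (\ref{log}), and put $u=\eta(2+iy)/2$ with $y$ real. The square bracket in (\ref{tau}) equals
\begin{align*}
2\,e^{-\frac{i}{2}\sum_j\theta_1(y-x_j)}\cos\Big(\frac{F_2(y)-\pi M}{2}\Big)
\prod_k\frac{\big(\sinh^2\eta+\sin^2(\eta(y-y_k)/2)\big)^{1/2}}{\sin(\eta(y-y_k)/2)} .
\end{align*}
As $y\to0$ the first term of (\ref{tau}) vanishes. By symmetry the phase tends to $1$ and $F_2(0)=0$. Pairing $y_k$ with $-y_k$, we find that $\tau(\eta)/\sinh^L\eta$ is equal to
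\begin{align}
\mathcal{E}=c\prod_{y_k>0}D(y_k),
\qquad
D(y)=\frac{\cosh2\eta-\cos\eta y}{1-\cos\eta y},
\qquad
c=\begin{cases}2,& M\text{ even},\\ 2F_2'(0)\,\eta^{-1}\sinh\eta,& M\text{ odd}.\end{cases}
\label{E}
\end{align}
We take (\ref{E}) as the definition of $\mathcal{E}$ for all $\eps>-\pi^2/4$ and all regular $\{x\},\{y\}$. It is a real-analytic function of these variables.

\section{Identification of the largest eigenvalue}

In this section $M$ is fixed.

\subsection{The limit $n\to\infty$}

\begin{lemma}\label{large}
For all sufficiently large $\eta$ the equations (\ref{log}) have exactly one real solution. It is regular, its Jacobian is non-zero, and it satisfies $\mathcal{E}=\Lambda_L(n)$.
\end{lemma}

\begin{proof}
Use the variables $\lambda_j=\eta x_j/2$ and $\mu_k=\eta y_k/2$. As $\eta\to\infty$, the function $\theta_m(2\lambda/\eta)-2\lambda$ tends to zero uniformly, together with its derivative. The left hand sides of (\ref{log}) are therefore small $C^1$ perturbations of
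\begin{align*}
2(2M+1)\lambda_j+2\delta,\qquad 2M\mu_k-2\delta,\qquad\text{where }\delta=\sum_j\lambda_j-\sum_k\mu_k .
\end{align*}
This linear map is the gradient of the positive definite form $(2M+1)\sum\lambda_j^2+M\sum\mu_k^2+\delta^2$. So there is a unique real solution, and its Jacobian is non-zero. Uniqueness forces it to be symmetric. It converges to
\begin{align*}
\lambda_j=\frac{\pi(2j-2M-1)}{2(2M+1)},\qquad \mu_k=\frac{\pi(2k-M-1)}{2M},
\end{align*}
and is therefore regular. Theorem {\bf\ref{nba}} applies, so $\mathcal{E}$ is an eigenvalue of $t$. In the limit, $\prod_{\mu_k\ne0}|2\sin\mu_k|$ equals $2$ for even $M$ and $M$ for odd $M$, while $F_2'(0)/\eta\to M$. Hence $q^{-M}\mathcal{E}\to1$.

Next we find the limiting spectrum of $q^{-M}t$. The trace of $t^N$ is a sum over oriented configurations of the torus in which the net upward flow is $1$. Each contractible loop contributes $n$, and each oriented non-contractible loop contributes $1$. Every layer has at least two vertices on non-contractible loops, and a contractible loop has at least six vertices. So there are at most $MN$ contractible loops.

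Equality requires every layer to consist of one edge of a non-contractible loop, together with $2M$ halves of hexagonal faces. The position of that edge determines the layer. For the hexagons to match across a row, the edge $a_jb_j$ must be followed in the next layer by $b_{j-1}a_j$, and the latter by $a_{j-1}b_{j-1}$; these choices do match. The $2L$ possible layers thus form a single cycle, and
\begin{align*}
\lim_{q\to\infty}\operatorname{tr}\,(q^{-M}t)^N=
\begin{cases}2L,& 2L\text{ divides }N,\\ 0,&\text{otherwise}.\end{cases}
\end{align*}
By Newton's identities, one eigenvalue of $q^{-M}t$ tends to each $2L$-th root of unity, and the rest tend to $0$. The same cycle of layers shows that $\Lambda_L(n)\ge n^M$. By Lemma {\bf\ref{intertwine}}, $q^{-M}\Lambda_L(n)$ must be the single eigenvalue which tends to $1$, and so it equals $q^{-M}\mathcal{E}$.
\end{proof}

\subsection{Sum rule for the largest roots}

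Let $A$ index the $r$ largest of the $x_j$, and let $B$ index the $s$ largest of the $y_k$. Add the corresponding equations (\ref{log}). Terms involving two of the chosen roots cancel, because $\theta_m$ is odd, and we obtain
\begin{multline}
L\sum_{j\in A}\theta_1(x_j)+\sum_{j\in A,\,k\notin B}\theta_1(x_j-y_k)+\sum_{k\in B,\,j\notin A}\theta_1(y_k-x_j)\\
-\sum_{j\in A,\,l\notin A}\big(\theta_2(x_j-x_l)+\pi\big)-\sum_{k\in B,\,l\notin B}\big(\theta_2(y_k-y_l)+\pi\big)=0 .
\label{sumrule}
\end{multline}
The first line has $Lr+r(M-s)+s(2M-r)$ terms, counted with multiplicity, and the second has $r(2M-r)+s(M-s)$. If every $\theta_m$ is replaced by $\pi-m\gamma$, the left hand side becomes
\begin{align}
(\pi-\gamma)\big(2(r^2-rs+s^2)+r\big).
\label{form}
\end{align}

\subsection{Compactness of the set of solutions}

\begin{lemma}\label{proper}
The regular solutions of (\ref{log}) for which $\eps$ lies in a given compact subset of $(-\pi^2/4,\infty)$ form a compact set.
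\end{lemma}

\begin{proof}
Take a sequence of such solutions. Passing to a subsequence, assume that $\eps\to\eps_0$ and that every root converges in $[-\infty,\infty]$. Let $r$ of the $x_j$ and $s$ of the $y_k$ tend to $+\infty$. We claim that $r=s=0$.

If $\eps_0>0$, this follows from regularity. If $\eps_0=-\gamma^2<0$, the limit of (\ref{sumrule}) says that (\ref{form}) vanishes, which forces $r=s=0$.

Suppose that $\eps_0=0$. All arguments in (\ref{sumrule}) tend to $+\infty$, so by monotonicity every $\theta_1$ is at least $\pi-o(1)$. For $\eps\le0$ we have $\theta_2\le\pi$. For $\eps>0$ we use $\theta_2(z)=2\pi-\theta_2(2\pi/\eta-z)$. In a term whose smaller root stays bounded, $z\le\pi/\eta+O(1)$, and so $\theta_2(z)\le\pi+o(1)$. By symmetry there are $r^2+s^2$ other terms, and in these $z<2\pi/\eta$ and $\theta_2(z)<2\pi$. Comparison with (\ref{form}) at $\gamma=0$ gives
\begin{align*}
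0\ \ge\ \pi\big(2(r^2-rs+s^2)+r\big)-\pi(r^2+s^2)=\pi\big((r-s)^2+r\big),
\end{align*}
and again $r=s=0$.

The limit is thus a finite symmetric solution. Its roots on each level are distinct, since the right hand sides of (\ref{log}) are distinct. If $\eps_0>0$, symmetry and (\ref{regimes}) give $F_1(\pi/\eta)=\pi(2M+1)$ and $F_2(\pi/\eta)=\pi M$. These values do not occur in (\ref{log}), so no root equals $\pi/\eta$. Hence the limit is regular.
\end{proof}

\subsection{Continuation to all $n>0$}

\begin{theorem}\label{ident}
For every $n>0$ there is a regular solution of (\ref{log}) such that $\Lambda_L(n)=\mathcal{E}$.
\end{theorem}

\begin{proof}
Use $\eps$ and the positive roots as coordinates on the open set $\Omega$ of regular data. Write the equations (\ref{log}) for the positive roots as $\Phi=0$; the others follow by symmetry. Let $J$ be the Jacobian of $\Phi$ with respect to the positive roots, and put $\Psi=\mathcal{E}-\Lambda_L(n)$. All of these functions are real-analytic on $\Omega$. The set $\{\Phi=0,\ J\ne0\}$ is an analytic curve on which $\eps$ is a local coordinate. Let $\Gamma$ be the union of those connected components of this curve on which $\Psi$ vanishes identically.

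Consider a point $z\in\Omega$ with $\Phi(z)=J(z)=0$. The complexified zero set of $\Phi$ has finitely many irreducible components at $z$. Those on which $J$ is not identically zero have dimension one, and on each of them $z$ is an isolated zero of $J$. By Puiseux's theorem, their real points near $z$ form finitely many arcs, analytically parametrized by an open interval and meeting only at $z$. The point $z$ cuts each arc into two halves. Since $\Psi$ is analytic in the parameter, either both halves belong to $\Gamma$ or neither does.

Consequently the closure $\overline{\Gamma}$ in $\Omega$ is a locally finite graph. All its vertices have even degree, and $\eps$ is strictly monotone on its edges. Choose $\eps_1<\eps_2$ which are not values of $\eps$ at vertices. By Lemma {\bf\ref{proper}}, the part of $\overline{\Gamma}$ over $[\eps_1,\eps_2]$ is a finite graph. Its points of odd degree are precisely those over $\eps_1$ and $\eps_2$, so their total number is even. For large $\eps_2$ there is exactly one point over $\eps_2$, by Lemma {\bf\ref{large}}. Hence there is a point over $\eps_1$.

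This covers all but countably many $\eps$, and Lemma {\bf\ref{proper}} extends the conclusion to the others. Both $\Phi$ and $\Psi$ vanish on $\overline{\Gamma}$.
\end{proof}

As an illustration, take $L=4$ and let $n\to0$. Then $\theta_2=0$, the equations reduce to $5\theta_1(x_2)=\pi$, and (\ref{E}) gives $\mathcal{E}=4\cos(\pi/5)=1+\sqrt5$. On the other hand, there are three link states up to translation, and the numbers of loop-free transitions between them form the matrix
$\left(\begin{smallmatrix}1&2&1\\1&0&1\\1&2&1\end{smallmatrix}\right)$,
whose largest eigenvalue is $1+\sqrt5$.

\section{Thermodynamic limit}

\subsection{Notation}

For $\eta=i\gamma$, put $p=\pi/\gamma$ and $K_m=\theta_m'/2\pi$. With $\widehat{h}(\omega)=\int h(x)e^{i\omega x}dx$, we have the standard transform
\begin{align}
K_m(x)=\frac{\gamma}{2\pi}\,\frac{\sin m\gamma}{\cosh\gamma x-\cos m\gamma},
\qquad
\widehat{K}_m(\omega)=\frac{\sinh((p-m)\omega)}{\sinh(p\omega)},
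\qquad 0<m\le p.
\label{K}
\end{align}
In particular $1+\widehat{K}_2=2\cosh\omega\,\widehat{K}_1$. It also follows that $\sinh(a\omega)/\sinh(b\omega)$ is the transform of a non-negative integrable function whenever $0\le a<b$.

Throughout this section we take a sequence $\gamma_M\in(0,\pi/2)$ tending to some $\gamma\in(0,\pi/2]$. For each $M$ we choose a regular solution of (\ref{log}) at $\eta=i\gamma_M$. The functions $\theta_1,\theta_2$ and their derivatives converge uniformly as $M\to\infty$.

\subsection{Condensation of the roots}

\begin{lemma}\label{condense}
The measures $L^{-1}\sum_j\delta_{x_j}$ and $L^{-1}\sum_k\delta_{y_k}$ converge weakly to the densities $\rho_1$ and $\rho_2$ given by
\begin{align}
\widehat{\rho}_1=\frac{\sinh2\omega}{\sinh3\omega},\qquad
\widehat{\rho}_2=\frac{\sinh\omega}{\sinh3\omega},
\label{rho}
\end{align}
and $F_a'/2\pi L\to\rho_a$ pointwise.
\end{lemma}

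\begin{proof}
Pass to a subsequence along which the two measures converge on $[-\infty,\infty]$. Since $|F_a'|\le CL$, consecutive roots of one level are at least $2\pi/CL$ apart. So on $\mathbb{R}$ the limits have bounded densities, which we denote by $\rho_1,\rho_2$.

Let $m_1,m_2$ be the limiting masses at $+\infty$. Apply (\ref{sumrule}) to the roots exceeding $X$, divide by $L^2$, and let $M\to\infty$ and then $X\to\infty$. The mass of the open interval $(X,\infty)$ tends to zero, so every $\theta_m$ may be replaced by its value at $+\infty$. By (\ref{form}) we get $m_1^2-m_1m_2+m_2^2=0$. Thus no mass escapes, and $\rho_1,\rho_2$ have integrals $2/3$ and $1/3$.

The functions $F_a/2\pi L$ now converge locally uniformly, together with their derivatives, to functions $G_a$ satisfying
\begin{align}
G_a'=K_1*S_a-K_2*\rho_a,\qquad S_1=\delta_0+\rho_2,\quad S_2=\rho_1 .
\label{G}
\end{align}
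Every point of the support of $\rho_a$ is a limit of roots, and the roots are ordered in the same way as the right hand sides of (\ref{log}). It follows that the Lipschitz function $G_a(x)-\int_0^x\rho_a$ vanishes on this support. Its derivative $\sigma_a=G_a'-\rho_a$ therefore satisfies $\sigma_a\rho_a=0$ almost everywhere.

Take the Fourier transform of (\ref{G}) and divide by $1+\widehat{K}_2$. The result is
\begin{align}
\rho_a+\sigma_a=h*S_a+R*\sigma_a,
\qquad
\widehat{h}=\frac{1}{2\cosh\omega},
\qquad
\widehat{R}=\widehat{h}\,\frac{\sinh((p-2)\omega)}{\sinh((p-1)\omega)} .
\label{holes}
\end{align}
Here $h$, $R$ and $S_a$ are non-negative, and $\int R<1/2$. Where $\sigma_a<0$ we have $\rho_a=0$, so the negative part of $\sigma_a$ obeys $\sigma_a^-\le R*\sigma_a^-$. Integrating this inequality gives $\sigma_a^-=0$. On the other hand $\int S_a=2\int\rho_a$ for both values of $a$, so integrating (\ref{holes}) gives $\int\sigma_a=0$. Hence $\sigma_a=0$.

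Equation (\ref{holes}) now reads $2\cosh\omega\,\widehat{\rho}_1=1+\widehat{\rho}_2$ and $2\cosh\omega\,\widehat{\rho}_2=\widehat{\rho}_1$. Its solution is (\ref{rho}), which does not depend on the subsequence.
\end{proof}

\subsection{Asymptotics of $\Lambda_L(n)$}

\begin{theorem}\label{asymp}
For $0\le n<2$ we have $L^{-1}\log\Lambda_L(n)\to f(n)$ as $L=3M+1\to\infty$.
\end{theorem}

\begin{proof}
If $n>0$, put $n_M=n$. If $n=0$, use the continuity of $\Lambda_L$ to choose $0<n_M<1/M$ with $\Lambda_L(0)\le\Lambda_L(n_M)\le2\Lambda_L(0)$. Write $n_M=2\cos\gamma_M$, and take the solutions provided by Theorem {\bf\ref{ident}}. It is enough to find the limit of $L^{-1}\log\mathcal{E}$.

Since $\rho_2(0)>0$, Lemma {\bf\ref{condense}} shows that $\log c=O(\log L)$ in (\ref{E}). The function $\log D$ is bounded away from the origin, where it has a logarithmic singularity. Since $F_2(0)=0$ and $|F_2'|\le CL$, the $k$-th positive root is at least $\pi k/CL$. The roots in a short interval $(0,\delta)$ therefore contribute $O(\delta\log(1/\delta))$, uniformly in $M$. We conclude that
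\begin{align*}
L^{-1}\log\mathcal{E}\ \longrightarrow\ \frac12\int_{-\infty}^{\infty}\rho_2(y)\log D(y)\,dy .
\end{align*}
By (\ref{K}) we have $\frac12\log D=\pi\int_0^2K_m\,dm$, and the Fourier transform of this function is
\begin{align*}
\frac{2\pi\sinh\omega\,\sinh((p-1)\omega)}{\omega\sinh(p\omega)} .
\end{align*}
Parseval's identity and (\ref{rho}) now give (\ref{f}).
\end{proof}

\section{Number of Hamiltonian cycles}

\subsection{Upper bound for a triangle}

So far we have fixed the number of holes. To remove this restriction, view the vertices of the honeycomb lattice as the unit triangles of the triangular lattice. The empty edges of a configuration then define a lozenge tiling. Let $\Delta_K$ be a lattice triangle of side $K$, which contains $K^2$ vertices. Let $W_K$ be the sum of $n^{\#\text{loops inside }\Delta_K}$ over its configurations, with no condition on the $3K$ edges which cross its boundary.

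\begin{lemma}\label{triangle}
For fixed $0<n<2$ we have $\log W_K\le\frac12K^2f(n)+O(K)$.
\end{lemma}

\begin{proof}
Fix a state of the boundary edges whose contribution to $W_K$ is at least $2^{-3K}W_K$. One class of the bipartition has $K$ more vertices in $\Delta_K$ than the other, and it carries all the boundary edges. So exactly $K$ of these edges are empty.

Tile the plane by repeatedly reflecting $\Delta_K$, with this boundary state, in its sides. The boundary states of neighbouring triangles agree, so the triangles can be filled independently. Along a horizontal line of the tiling the three sides appear in turn, with period $3K$. For $M$ and $N$ divisible by $K$, we obtain configurations on a cylinder of circumference $3M$ with $N$ layers. They are made of $6MN/K^2$ triangles and have $M$ holes in each row. Only $O(MN/K)$ loops meet more than one triangle.

Fix a strand in the bottom row. It crosses a horizontal side of a lozenge, from which a chain of $N$ lozenges, joined along horizontal sides, runs to the top. Cut the cylinder along one side of this chain and insert a second copy of the chain. This operation is injective, keeps the number of holes, and increases the circumference to $L=3M+1$. It changes the number of loops by $O(N)$. Attaching a fixed link state at the bottom creates at most $M$ further loops. Hence
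\begin{align*}
\big(2^{-3K}W_K\big)^{6MN/K^2}\le e^{O(MN/K+N+M)}\sum_{\alpha,\beta}\big(T(n)^N\big)_{\beta\alpha},
\end{align*}
where the implied constant depends only on $n$. Take logarithms, divide by $MN$, and let $N\to\infty$ and then $M\to\infty$. Theorem {\bf\ref{asymp}} gives the result.
\end{proof}

\subsection{Main result}

\begin{theorem}\label{main}
The following statements hold.
\begin{enumerate}
\item[{\bf 1.}] Let $L\to\infty$ with $L\equiv1\pmod 3$, and let $N/L^3\to\infty$. Then for every $0\le n\le2$,
\begin{align}
\frac{\log Z_{L,N}(n)}{LN}\longrightarrow f(n).
\label{limit}
\end{align}
In particular, the number of Hamiltonian cycles of the torus is $(3^{3/4}/2)^{V+o(V)}$, where $V=2LN$.
\item[{\bf 2.}] Consider any sequence of tori with $L,N\to\infty$, or any sequence of finite subgraphs of the honeycomb lattice in which the proportion of vertices of degree less than three tends to zero. If $V$ is the number of vertices, then the number of Hamiltonian cycles is at most $(3^{3/4}/2)^{V+o(V)}$.
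\end{enumerate}
\end{theorem}

\begin{proof}
Take a sequence of graphs as in {\bf 2}, and let $Z(n)$ be the sum of $n^{\#\text{loops}-1}$ over their configurations. For fixed $K$, all but $o(V)$ vertices are covered by disjoint copies of $\Delta_K$ in which every vertex has degree three. The loops not contained in one copy number $O(V/K)+o(V)$, and the edges not incident to any copy have $e^{o(V)}$ states. By Lemma {\bf\ref{triangle}}, letting $K\to\infty$ last,
\begin{align}
\limsup\frac{\log Z(n)}{V}\le\frac{f(n)}{2},\qquad 0<n<2 .
\label{upper}
\end{align}
We have $Z(0)\le Z(n)$ and $Z(2)\le(2/n)^VZ(n)$, and $f$ is continuous on $[0,2]$. So (\ref{upper}) also holds at $n=0$ and $n=2$. By Appendix {\bf A}, $e^{f(0)/2}=3^{3/4}/2$. This proves {\bf 2} and the upper bound in {\bf 1}.

Under the hypotheses of {\bf 1} we have $d=o(N)$. For $0\le n<2$, the lower bound follows from (\ref{lower}) and Theorem {\bf\ref{asymp}}. For $n=2$ it follows from $Z_{L,N}(2)\ge Z_{L,N}(n)$ and the continuity of $f$.
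\end{proof}

\section{Discussion}

Theorem {\bf\ref{main}} establishes the predictions (\ref{suzuki}) and (\ref{f}) in the geometry of the transfer matrix, where they were made, and shows that the limit $n\to0$ commutes with the thermodynamic limit there. It also shows that no choice of boundary can increase the growth rate of Hamiltonian cycles. At finite size, Theorem {\bf\ref{ident}} expresses the largest eigenvalue in the one-leg sector through real Bethe roots, for every $n>0$.

The lower bound has two restrictions. The condition $L\equiv1\pmod3$ selects a sector in which no loop can encircle the cylinder, so that no twist is needed and the roots are symmetric. The condition $N\gg L^3$ comes from Lemma {\bf\ref{connect}}, where strands are joined one pair at a time. We have not proved a matching lower bound for other tori or for planar regions. For the latter some condition on the shape is necessary, since many regions have no Hamiltonian cycle at all.

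Finally, Lemma {\bf\ref{condense}} gives only the leading order in $L$. The central charge and the exponents of compact polymers predicted in \cite{bsy,bn} depend on the correction of order $1/L$ to $\log\Lambda_L(n)$ and its analogues in other sectors, which we have not addressed.

\appendix
\section{Evaluation of $f(0)$}

Put $p=2$ in (\ref{f}). Then $f(0)=\int_0^\infty\psi(\omega)\,d\omega/\omega$, where
\begin{align*}
\psi(\omega)=\frac{\tanh\omega}{2\cosh2\omega+1}
=\frac{1}{e^{2\omega}-1}-\frac{4}{e^{4\omega}-1}+\frac{3}{e^{6\omega}-1}.
\end{align*}
For $\operatorname{Re}s>1$, integrating the three terms separately gives
\begin{align*}
\int_0^\infty\psi(\omega)\,\omega^{s-1}d\omega=2^{-s}\,\Gamma(s)\,\zeta(s)\,\big(1-2^{2-s}+3^{1-s}\big).
\end{align*}
Since $\psi(\omega)=O(\omega)$ at the origin, the left hand side is analytic for $\operatorname{Re}s>-1$. Letting $s\to0$ and using $\zeta(0)=-1/2$, we obtain
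\begin{align*}
f(0)=-\tfrac12\,(4\log2-3\log3)=\log\frac{3\sqrt3}{4},
\qquad
e^{f(0)/2}=\frac{3^{3/4}}{2}.
\end{align*}

\end{document}
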